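\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sl}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
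\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Zhu}{Zhu}
\DeclareMathOperator{\wt}{wt}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem*{MainTh}{Main Theorem}
\newtheorem{Pro}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Ex}[Th]{Example}
\numberwithin{equation}{section}

\title{Modular data of exceptional W-algebras and the Springer correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the simple modules and the modular $S$-matrix of every exceptional $W$-algebra, in the Ramond sector when the nilpotent element is not even. The answer is the same in all types. It is the formula of Frenkel, Kac and Wakimoto for principal $W$-algebras, with a matrix coefficient of the Springer representation inserted in one of its two sums. The proof starts from Arakawa's theorem that Zhu's algebra commutes with the Drinfeld--Sokolov reduction. We show that traces on Zhu's algebra are, to leading order, periods over cycles in the Springer fiber, and that these leading terms determine the modular transformation.
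\end{abstract}

\section{Introduction}

Let $\g$ be a simple Lie algebra of rank $\ell$, let $k$ be an admissible level, and put $\kappa=k+h^\vee=p/q$ in lowest terms. The associated variety of the simple affine vertex algebra $L_k(\g)$ is the closure of a nilpotent orbit \cite{Ara15a}. For $f$ in this orbit the simple $W$-algebra $\W_k(\g,f)$ is called \emph{exceptional}. It is $C_2$-cofinite \cite{Ara15a}, and its rationality, conjectured by Kac and Wakimoto \cite{KW08} and by Arakawa, was established in \cite{Ara15b,AvE23,McR}. The trace functions
\[
\Tr_M(a,\tau)=\tr_M o(a)\,\qq^{L_0-\mathbf{c}/24},\qquad \qq=e^{2\pi i\tau},
\]
of its simple Ramond twisted modules span a representation of $SL_2(\Z)$. (If $f$ is even, Ramond twisted modules are just modules.) Thus there is a matrix $\bS$ with
\begin{equation}\label{eq:defS}
\Tr_M(a,-1/\tau)=\tau^{j}\sum_{M'}\bS_{M,M'}\Tr_{M'}(a,\tau)
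\end{equation}
for $a$ of weight $j\in\Z$ in Zhu's grading \cite{Zhu96,vE13}. The purpose of this paper is to list the simple modules and to compute $\bS$ for all exceptional $W$-algebras.

Let $d$ be the dimension of the Springer fiber $\mathcal{B}_f$, and put
\[
\Hs=H_{2d}(\mathcal{B}_f,\C).
\]
The Weyl group $W$ and the component group $A$ of $f$ act on $\Hs$. They preserve the form $(\ ,\ )$ given by $(-1)^d$ times the intersection form of the Slodowy variety. For a weight $\lam$ with integral root system $\Delta(\lam)$ and integral Weyl group $W_\lam$, put
\[
\Hs_\lam=\{c\in\Hs\mid wc=\eps(w)c\text{ for all }w\in W_\lam\}.
\]
Let $Pr^k\subset P+\kappa P^\vee$ be the set of $\rho$-shifted admissible weights of level $k$ (Section \ref{sec:reduction}). Let $[Pr^k_\circ]$ be a set of representatives, up to $W$-conjugacy, of those $\lam\in Pr^k$ with $|\Delta(\lam)|=2d$. For such $\lam$ we define in Section \ref{sec:cycles} an orthogonal basis $\bB_\lam$ of $\Hs_\lam$, in terms of Springer fibers only. If $\Delta(\lam)$ is the root system of a Levi subalgebra, then $\bB_\lam$ consists of classes of flag varieties of that Levi subalgebra, one for each polarization of $f$ of this type.

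\begin{MainTh}
Let $\W_k(\g,f)$ be an exceptional $W$-algebra.
\begin{enumerate}
\item Its simple Ramond twisted modules are in $A$-equivariant bijection with the pairs $(\lam,c)$, where $\lam\in[Pr^k_\circ]$ and $c\in\bB_\lam$. The lowest eigenvalue of $L_0-\mathbf{c}/24$ on the module $(\lam,c)$ is $|\lam|^2/2\kappa-(\ell+2d)/24$.
\item Write $\lam=\nu-\kappa\xi$ and $\lam'=\nu'-\kappa\xi'$ with $\nu,\nu'\in P$ and $\xi,\xi'\in P^\vee$. Put $N_\kappa=[P+\kappa P^\vee:Q\cap\kappa Q^\vee]$. Then
\begin{align*}
\bS_{(\lam,c),(\lam',c')}={}&\frac{i^{d}\,e^{2\pi i((\nu|\xi')+(\xi|\nu'))}}{|W_\lam|\,|W_{\lam'}|\,\sqrt{N_\kappa}}
\sum_{w\in W}\eps(w)e^{-2\pi i(w\nu|\nu')/\kappa}\\
&\times\sum_{y\in W}\eps(y)\,(yc,c')\,e^{-2\pi i\kappa(y\xi|\xi')}.
\end{align*}
\end{enumerate}
\end{MainTh}

For even $f$, and in particular for distinguished $f$, this gives all fusion rules by Verlinde's formula \cite{Hua08}. For $f=0$ it is the formula of Kac and Peterson.

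For principal $f$ we have $\Hs=\C$, and Main Theorem is due to Frenkel, Kac and Wakimoto \cite{FKW92}, Arakawa \cite{Ara07,Ara15b}, and Arakawa and van Ekeren \cite{AvE19}. Kac and Wakimoto \cite{KW08} transformed the Euler--Poincar\'e characters for $f$ of standard Levi type. Arakawa and van Ekeren \cite{AvE23} classified the simple modules for a class containing type $A$ and the simply laced subregular cases, and computed $\bS$ in the latter. Type $A$ is treated further in \cite{ABvEY}. To our knowledge no general formula was known. One difficulty is that $f$ need not admit a good even grading. A more serious one is that $A$ may permute the simple modules nontrivially, as Fasquel \cite{Fas22} found for $\mathfrak{sp}_4$. Modules in one $A$-orbit have the same $\qq$-character and lie over the same primitive ideal of $U(\g)$. The nontrivial local systems in the Springer correspondence are what separates them in our formula.

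\smallskip
The proof goes as follows. Its starting point is the key result of \cite{Ara15b}: Zhu's functor carries the quantized Drinfeld--Sokolov reduction to its finite-dimensional analogue on Harish-Chandra bimodules. We use this to pass from the top of a module to its trace function on a torus. A simple module over the finite $W$-algebra $\U$ lies in a coherent family, whose traces are polynomials in the central character. We prove that the space of such polynomial traces is $\Hs$, and that their leading terms are periods. We then expand $\Tr_M(a,\tau)$ in theta series with these polynomials as coefficients. Only the leading term of the expansion is accessible. It shows that $\bS$ differs from the matrix in Main Theorem by a unipotent factor. Both matrices are unitary, so the factor is trivial.

Several ideas come from elsewhere. Coherent families and dimension polynomials are classical \cite{Jan83}. Finite-dimensional $\U$-modules were related to $\Hs$ by Dodd \cite{Dod14} and by Bezrukavnikov and Losev \cite{BL18}, whose results also count the modules over a primitive ideal. Our period formula is modelled on the trace densities of deformation quantization \cite{NT95}. The vanishing argument of Section \ref{sec:reduction} adapts \cite{Ara07,Ara11} to Whittaker modules, which were used for principal $f$ by Dhillon and Raskin \cite{DR}.

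\smallskip
Section \ref{sec:coherent} introduces coherent traces and Section \ref{sec:periods} identifies them with $\Hs$. Section \ref{sec:cycles} finds the cycles of the simple $\U$-modules. Section \ref{sec:reduction} expands the trace functions, and Section \ref{sec:theta} transforms the resulting theta series. Main Theorem is proved in Section \ref{sec:proof}.

\smallskip
\noindent{\em Notation.}
$G$ is the adjoint group of $\g$, $\Delta$ the root system, and $\eps$ the sign character of $W$. The lattices $Q,P,Q^\vee,P^\vee$ are placed in $\h^*$ by the normalized form $(\ |\ )$. The Verma module $M(\lam)$ and its simple quotient $L(\lam)$ have highest weight $\lam-\rho$. We write $U=U(\g)$ and identify its center $Z$ with $\C[\h^*]^W$. The letter $F$ denotes a finite-dimensional $G$-module. For an algebra $R$ we put $HH_0(R)=R/[R,R]$.

\section{Coherent traces on finite $W$-algebras}\label{sec:coherent}

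In Sections \ref{sec:coherent}--\ref{sec:cycles}, $\g$ is semisimple and $f$ is any nilpotent element. Let $\{e,h,f\}$ be an $\mathfrak{sl}_2$-triple, $\g=\bigoplus\g_j$ the grading by $\frac12\operatorname{ad}h$, and $\chi=(f|\cdot)$. Put $\m=\m_{1/2}\oplus\g_{\geq1}$ with $\m_{1/2}\subset\g_{1/2}$ Lagrangian.

The finite $W$-algebra $\U=U(\g,f)$ is free over its center $Z$. It has the Kazhdan filtration $K_j\U$, $j\in\frac12\Z_{\geq0}$, with $\gr\U=\C[\Sl]$, where $\Sl$ is the Slodowy slice. For $\mu\in\h^*$ let $U_\mu$, $\U_\mu$ and $\Sl_\mu$ be the corresponding fibers. We have $\dim\Sl_\mu=2d$ and $\dim\g^f=\ell+2d$. We use the following known results.

\begin{enumerate}
\item[(A)] \cite{Skr02}. Call a $\g$-module \emph{Whittaker} if $x-\chi(x)$ acts locally nilpotently for all $x\in\m$. On such modules $H^\bullet(\m,N\otimes\C_{-\chi})$ is concentrated in degree $0$. It defines an equivalence $\Wh$ with $\U$-modules. The inverse is $Y\otimes_\U-$, where $Y=U\otimes_{U(\m)}\C_\chi$ is a free right $\U$-module.
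\item[(B)] \cite{Gin09,Los11}, \cite[\S3]{Ara15b}. The reduction $B\mapsto B_\dagger$ is an exact monoidal functor from Harish-Chandra bimodules to $\U$-bimodules. One has $\Wh(B\otimes_UN)=B_\dagger\otimes_\U\Wh(N)$, $\gr B_\dagger=(\gr B)|_\Sl$, and $H_{i}(\m,B\otimes\C_\chi)=0$ for $i>0$.
\item[(C)] \cite{BG80,Jan83}. Let $\lam$ be regular and dominant. Then $B\mapsto B\otimes_UM(\lam)$ is an equivalence from finitely generated $G$-integrable Harish-Chandra $(U,U_\lam)$-bimodules to the category $\mathcal{O}$ with highest weights in $\lam-\rho+Q$. The projective objects are the summands of the $F\otimes U_\lam$. If $J_\lam=\operatorname{Ann}L(\lam)$, then $U/J_\lam$ corresponds to $L(\lam)$, and $\ch L(\lam)=\sum_{w\in W_\lam}\eps(w)\ch M(w\lam)$.
\item[(D)] \cite{Jos85,Los11}. For such $\lam$, $\Var J_\lam$ is the closure of the orbit that corresponds to the truncated induction of $\eps$ from $W_\lam$. It has dimension $|\Delta|-|\Delta(\lam)|$. The algebra $(U/J_\lam)_\dagger$ is zero if $f\notin\Var J_\lam$. If $\Var J_\lam=\overline{G\cdot f}$, it is finite-dimensional and semisimple, and $A$ acts transitively on the set $\Irr_\lam$ of its simple modules.
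\item[(E)] \cite{ES10}. For every $\mu$, both $HH_0(\U_\mu)$ and $\C[\Sl_\mu]/\{\C[\Sl_\mu],\C[\Sl_\mu]\}$ have dimension $\dim\Hs$.
\end{enumerate}
By (E) and the graded Nakayama lemma, $HP_0=\C[\Sl]/\{\C[\Sl],\C[\Sl]\}$ is a free $Z$-module of rank $\dim\Hs$. Likewise $HH_0(\U)$ is a projective $Z$-module of that rank.

The bimodule $B_F=(F\otimes U)_\dagger$ is a free right $\U$-module. By (B) it has a basis $b_r$ which lifts a homogeneous basis of $F$. Let $\hat u$ be the matrix of left multiplication by $u\in\U$. We say that a matrix has degree at most $j$ if its $(r,s)$ entry has degree at most $j+\deg b_s-\deg b_r$. If $u\in K_j\U$, then $\hat u-u\cdot\mathrm{Id}$ has degree at most $j-1$.

The matrix trace $T_F(u)=\tr\hat u$ is an operator on $HH_0(\U)$, and $T_FT_{F'}=T_{F\otimes F'}$. So the representation ring $\C[Q]^W$ acts on $HH_0(\U)$. The operator $T_F-\dim F$ lowers the filtration. Hence
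\begin{equation}\label{eq:unip}
\text{the augmentation ideal of $\C[Q]^W$ acts locally nilpotently on $HH_0(\U)$.}
\end{equation}
Note that this ideal generates an ideal of $\C[Q]$ whose radical is the augmentation ideal of $\C[Q]$.

A \emph{coherent trace} is a $Z$-linear map $t:HH_0(\U)\to\C[\h^*]$ such that, for all $F$,
\begin{equation}\label{eq:coh}
t(T_Fu)(\mu)=\sum_\nu\dim F_\nu\cdot t(u)(\mu+\nu).
\end{equation}
Let $\T$ be the space of coherent traces. The reductive centralizer of $f$ acts on it, and $W$ acts by $(wt)(u)(\mu)=t(u)(w^{-1}\mu)$.

Call $\mu$ \emph{generic} if $\Delta(\mu)=\emptyset$ and the numbers $|\mu+\nu|^2$, $\nu\in Q$, are distinct. Generic weights are Zariski dense. An endomorphism $\phi$ of the bimodule $F\otimes U$ acts on $B_F$. It also acts on $F\otimes M(\mu)$ and on the subquotients $F_\nu\otimes M(\mu+\nu)$ of its standard filtration. Its trace $\tr_\nu\phi$ on $F_\nu$ is a polynomial in $\mu$.

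\begin{Lem}\label{lem:transfer}
For $t\in\T$ we have $t(\tr(\hat u\phi))(\mu)=\sum_\nu(\tr_\nu\phi)(\mu)\,t(u)(\mu+\nu)$.
\end{Lem}
\begin{proof}
We may take $\mu$ generic. By (C), $\End(F\otimes U_\mu)=\prod_\nu\End F_\nu$. Since $\phi$ commutes with $\hat u$, the left side is a trace on this algebra as a function of $\phi$. So it equals $\sum_\nu\gamma_\nu\tr_\nu\phi$ for some numbers $\gamma_\nu$. Take for $\phi$ the left multiplication by $z\in Z$ and apply \eqref{eq:coh} to $zu$. The central characters of the $\mu+\nu$ are distinct, so $\gamma_\nu=t(u)(\mu+\nu)$.
\end{proof}

Let $\Omega=|\mu|^2\in Z$. For a weight $\nu$ of $F$, the matrix
\begin{equation}\label{eq:proj}
\mathsf{e}_\nu=\prod_{\nu'\neq\nu}\frac{\hat\Omega-|\mu+\nu'|^2}{|\mu+\nu|^2-|\mu+\nu'|^2}
\end{equation}
over $\U\otimes_Z\C(\h^*)$ is the projector onto the part with left central character $\mu+\nu$. The product is over the other weights of $F$.

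\begin{Lem}\label{lem:many}
$\dim\T\geq\dim\Hs$.
\end{Lem}
\begin{proof}
For generic $\mu$ let $B_{\mu+\nu,\mu}$ be the bimodule which corresponds to $M(\mu+\nu)$ under (C). These bimodules compose, so they are invertible, and $F\otimes U_\mu=\bigoplus_\nu F_\nu\otimes B_{\mu+\nu,\mu}$. Taking traces on their reductions gives maps
\[
T_\nu:HH_0(\U_{\mu+\nu})\to HH_0(\U_\mu),\qquad T_\nu T_{\nu'}=T_{\nu+\nu'}.
\]
We have $T_\nu u=\tr(\hat u\mathsf{e}_\nu)/\dim F_\nu$, so $T_\nu$ is rational in $\mu$. We get an action of $Q$ on $\mathcal{N}=HH_0(\U)\otimes_Z\C(\h^*)$, semilinear over translations. It satisfies $\sum_\nu\dim F_\nu\,T_\nu=T_F$ on $HH_0(\U)$.

By \eqref{eq:unip}, $HH_0(\U)$ lies in the subspace $\mathcal{N}'$ on which $Q$ acts locally unipotently. The operators $\log T_\nu$ and $\C[\h^*]$ make $\mathcal{N}'$ a module over the Weyl algebra on which the derivatives are locally nilpotent. Therefore $\mathcal{N}'=\C[\h^*]\otimes\mathcal{N}^Q$, and $\mathcal{N}=\C(\h^*)\otimes\mathcal{N}^Q$. So $\dim\mathcal{N}^Q=\dim\Hs$, and every nonzero linear form on $\mathcal{N}^Q$ gives a nonzero coherent trace.
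\end{proof}

Let $\lam$ be regular and dominant. For regular dominant $\mu\in\lam+Q$ let $R_\mu$ be the simple bimodule which corresponds to $L(\mu)$ under (C). Thus $R_\lam=U/J_\lam$, and $R_\mu\otimes-$ is the translation functor from $\lam$ to $\mu$ on $R_\lam$-modules. Define classes $[R_\mu]$ for all $\mu\in\lam+Q$ by $[R_{w\mu}]=\eps(w)[R_\mu]$, $w\in W_\lam$. The character formula in (C) gives
\begin{equation}\label{eq:family}
[F\otimes R_\mu]=\sum_\nu\dim F_\nu\,[R_{\mu+\nu}].
\end{equation}
Distinct regular dominant weights in $\lam+Q$ have distinct central characters, and simple modules in $\mathcal{O}$ have no self-extensions. So $F\otimes R_\mu$ is semisimple.

Suppose that $\Var J_\lam=\overline{G\cdot f}$, and let $E\in\Irr_\lam$. For regular dominant $\mu$, the module $E_\mu=(R_\mu)_\dagger\otimes_\U E$ is simple and finite-dimensional. For other $\mu\in\lam+Q$ we regard $E_\mu$ as a virtual module.

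\begin{Lem}\label{lem:tE}
There is a unique $t_E\in\T$ with $t_E(u)(\mu)=\tr_{E_\mu}u$ for $\mu\in\lam+Q$. It satisfies $wt_E=\eps(w)t_E$ for $w\in W_\lam$.
\end{Lem}
\begin{proof}
By \eqref{eq:family} the functions $\mu\mapsto\tr_{E_\mu}u$ satisfy \eqref{eq:coh}. By \eqref{eq:unip} each of them is killed by a power of the augmentation ideal of $\C[Q]$, so it is a polynomial.
\end{proof}

\section{Periods and the Springer representation}\label{sec:periods}

Let $\varpi:\tilde\Sl\to\Sl\times_{\h^*/W}\h^*$ be the simultaneous resolution, and let $\omega$ be the relative symplectic form of $\tilde\Sl\to\h^*$. This family is smoothly trivial, and $\tilde\Sl_0$ retracts to $\mathcal{B}_f$. So $\Hs=H_{2d}(\tilde\Sl_\mu)$ for every $\mu$. For regular $\mu$ we have $\tilde\Sl_\mu=\Sl_\mu=\Sl_{w\mu}$. The resulting action of $W$ on $\Hs$ is Springer's \cite{Slo80,Hot81}. As a $W\times A$-module, $\Hs$ is multiplicity free and its summands are defined over $\mathbb{R}$. The form $(\ ,\ )$ is positive definite on real classes \cite{dCM02}.

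For $c\in\Hs$ and $a\in\C[\Sl]$ we write $\int_ca$ for the function $\mu\mapsto\int_{c\subset\tilde\Sl_\mu}a\,\omega^d$. If $a$ is homogeneous of degree $j$, this is homogeneous of degree $j+d$. For regular $\mu$ the variety $\Sl_\mu$ is affine and symplectic. By the algebraic de Rham theorem, the periods then identify $\Hs$ with the space of linear forms on $\C[\Sl_\mu]$ that kill Poisson brackets.

\begin{Th}\label{th:periods}
There is a $W\times A$-equivariant isomorphism $\T\to\Hs$, $t\mapsto c$, such that for $u\in K_j\U$ with symbol $a$,
\[
t(u)=\int_ca+(\text{terms of degree less than }j+d).
\]
\end{Th}

The point is that translation is the Gauss--Manin connection to first order. Fix $\nu\in Q$ and an $F$ with $\dim F_\nu=1$, so that $T_\nu u=\tr(\hat u\mathsf{e}_\nu)$. Let $X$ be the part of $\Sl\times_{\h^*/W}\h^*$ over the complement of the root hyperplanes and of the hyperplanes $(\mu|\nu-\nu')=0$, where $\nu'\ne\nu$ is a weight of $F$.

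\begin{Lem}\label{lem:GM}
There is a regular vector field $\mathsf{v}$ on $X$, lifting $\partial_\nu$, with the following property. If $u\in K_j\U$ has symbol $a$, then $T_\nu u-u$ has degree at most $j-1$, and its symbol $\mathsf{D}a$ satisfies $(\mathsf{D}a)\,\omega^d=\operatorname{Lie}_{\mathsf{v}}(a\,\omega^d)$.
\end{Lem}
\begin{proof}
The algebra $\U\otimes_Z\C[\h^*]$ is Noetherian, and its associated graded is the domain $\C[\Sl\times_{\h^*/W}\h^*]$. So the degree extends to its skew field of fractions $\mathcal{D}$. Commutators in $\mathcal{D}$ lower the degree by at least $1$ and induce the Poisson bracket.

The matrix $\hat\Omega-\Omega$ has degree $1$, and its symbol at $x\in\Sl$ is the action of $2x$ on $F$. By \eqref{eq:proj}, each $\mathsf{e}_{\nu'}$ has degree $0$, and its symbol is the projector onto the eigenspace of $x$ with eigenvalue $(\mu|\nu')$. The rank of $\mathsf{e}_{\nu'}$ over $\mathcal{D}$ is at least that of its symbol, and the ranks add up to $\dim F$. So $\mathsf{e}=\mathsf{e}_\nu$ has rank one.

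Choose $s$ such that $\mathsf{e}_{ss}$ has nonzero symbol in degree $0$. Let $v$ be the $s$-th column of $\mathsf{e}$, and let $w$ be $\mathsf{e}_{ss}^{-1}$ times its $s$-th row. Then $\mathsf{e}=vw$, $wv=1$, and $\deg v_r+\deg w_r\leq0$ for all $r$. Since $\hat u$ commutes with $\mathsf{e}$, the map $\alpha(u)=w\hat uv$ is a homomorphism $\U\to\mathcal{D}$. The element
\[
\alpha(u)-u=\sum_rw_r[u,v_r]+w(\hat u-u)v
\]
has degree at most $j-1$. Let $\mathsf{v}_0(a)$ be its symbol. As $\alpha$ is a homomorphism, $\mathsf{v}_0$ is a derivation of the product and of the bracket. As $\alpha(z)=z(\mu+\nu)$ for $z\in Z$, it lifts $\partial_\nu$. So $\mathsf{v}_0$ is a rational vector field which preserves $\omega^d$. Now
\[
T_\nu u=\sum_rv_r\alpha(u)w_r=\alpha(u)+\sum_r[v_r,\alpha(u)w_r].
\]
Therefore $\mathsf{D}a=\mathsf{v}_0(a)+\sum_r\{\bar v_r,a\bar w_r\}$, where bars denote symbols. This is the asserted formula, with $\mathsf{v}=\mathsf{v}_0+\sum_r\bar w_r\{\bar v_r,\cdot\}$. Finally, $\mathsf{D}a$ is regular on $X$ by \eqref{eq:proj}, we have $\mathsf{v}(a)=\mathsf{D}a-a\mathsf{D}1$, and $X\to\Sl$ is \'etale. So $\mathsf{v}$ is regular.
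\end{proof}

\begin{proof}[Proof of Theorem \ref{th:periods}]
Let $0\neq t\in\T$. Since $HP_0$ is finitely generated over $Z$, the numbers $\deg t(u)-\deg u$ have a maximum $d'$. For $u\in K_j\U$ with symbol $a$, let $\bar t(a)$ be the part of $t(u)$ of degree $j+d'$. Then $\bar t$ is nonzero and $Z$-linear, and it kills Poisson brackets. Hence $\bar t(a)(\mu)=\int_{c(\mu)}a\,\omega^d$ for a holomorphic function $c(\mu)\in\Hs$ of regular $\mu$.

By Lemma \ref{lem:transfer},
\[
t(T_\nu u-u)(\mu)=t(u)(\mu+\nu)-t(u)(\mu).
\]
The parts of degree $j+d'-1$ give $\bar t(\mathsf{D}a)=\partial_\nu\bar t(a)$. On the other hand, Lemma \ref{lem:GM} gives $\int_c\mathsf{D}a=\partial_\nu\int_ca$ for every constant $c$. Thus all periods of $\partial_\nu c(\mu)$ vanish. As $\nu\in Q$ is arbitrary, $c(\mu)$ is a nonzero constant $c$. Homogeneity then gives $d'=d$.

So $t\mapsto c$ is linear and injective. It is equivariant by construction, and it is onto by Lemma \ref{lem:many}.
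\end{proof}

For $u\in\U$ define $\pp_u\in\Hom(\T,\C[\h^*])$ by $\pp_u(t)=t(u)$. Put $\mathcal{P}=\{\pp_u\mid u\in\U\}$ and $\mathcal{P}_j=\{\pp_u\mid u\in K_j\U\}$.

\begin{Co}\label{co:P}
$\mathcal{P}_j$ consists of all elements of $\mathcal{P}$ of degree at most $j+d$. The space $\mathcal{P}$ is graded by degree and is stable under the Laplacian $\nabla^2$.
\end{Co}
\begin{proof}
The module $HP_0$ is torsion free, so a symbol whose periods all vanish is a sum of brackets. Thus if $u\in K_j\U$ and $\deg\pp_u<j+d$, then $u\in K_{j-1/2}\U+[\U,\U]$. This gives the first assertion.

By \eqref{eq:coh}, $\mathcal{P}$ is stable under the operators $\sum_\nu\dim F_\nu\,e^{\partial_\nu}$. On polynomials of bounded degree, $\nabla^2$ is a linear combination of these. So $\mathcal{P}$ is stable under $\nabla^2$, under $\Omega$, and under their commutator. Hence it is stable under the Euler operator.
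\end{proof}

\section{The cycles of finite-dimensional modules}\label{sec:cycles}

For $E\in\Irr_\lam$ let $c_E^0\in\Hs_\lam$ be the cycle attached to $t_E$ by Theorem \ref{th:periods}. We show that these cycles form an orthogonal basis for an Euler form, and then we locate them. The Euler form is the pairing on Hochschild homology studied in \cite{Shk13}.

\begin{Lem}\label{lem:euler}
There is a $W\times A$-invariant bilinear form $\langle\ ,\ \rangle$ on $\T$ such that, for $E,E'\in\Irr_\lam$,
\[
\langle t_{E'},t_E\rangle=\sum_i(-1)^i\dim\Tor_i^{\U_\lam}(E'^*,E).
\]
\end{Lem}
\begin{proof}
Let $\mu$ be regular. By (A) and (B), $R\Hom_{U_\mu}(Y\otimes_Z\C_\mu,N)=\Wh(N)$ for Whittaker $U_\mu$-modules $N$. So $\Wh$ preserves Ext groups. By Beilinson--Bernstein localization, $U_\mu$ has global dimension at most $|\Delta|$, and hence so does $\U_\mu$. The algebra $\U\otimes\U^{op}$ is a finite $W$-algebra for $\g\oplus\g$. Thus $\U_\mu\otimes\U_\mu^{op}$ has global dimension at most $2|\Delta|$.

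Let $Z'$ be $Z$ with the discriminant inverted. Put $\U'=\U\otimes_ZZ'$ and $\U^e=\U'\otimes_{Z'}\U'^{op}$. The bound just found holds for the fiber of $\U^e$ at every prime of $Z'$, by extension of scalars. Resolve $\U'$ by finitely generated free $\U^e$-modules. The $2|\Delta|$-th syzygy is flat over $Z'$, and all its fibers are projective. By Noetherian induction on $\operatorname{Spec}Z'$ it is flat over $\U^e$, hence projective. So $\U'$ is a perfect $\U^e$-module, and it has a Hattori--Stallings rank
\[
\mathrm{eu}\in HH_0(\U^e)=HH_0(\U')\otimes_{Z'}HH_0(\U').
\]
Put $\langle t',t\rangle=(t'\otimes t)(\mathrm{eu})$. This is a regular function of regular $\mu$. For generic $\mu$ the Morita equivalence $(B_{\mu+\nu,\mu})_\dagger$ preserves $\mathrm{eu}$. By Lemma \ref{lem:transfer} the function is therefore $Q$-periodic, hence constant. Invariance follows. The value at $\mu=\lam$ is the stated Euler characteristic.
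\end{proof}

\begin{Pro}\label{pro:basis}
Let $\lam$ be regular and dominant. If $f\notin\Var J_\lam$, then $\Hs_\lam=0$. If $\Var J_\lam=\overline{G\cdot f}$, then the $c_E^0$, $E\in\Irr_\lam$, form a basis of $\Hs_\lam$, and $\langle t_{E'},t_E\rangle=|W_\lam|\,\delta_{E',E}$.
\end{Pro}
\begin{proof}
Let $B$ be a projective bimodule as in (C), and let $t\in\T$. Apply Lemma \ref{lem:transfer} to a lift of the idempotent that defines $B$. We get
\begin{equation}\label{eq:projtr}
t(\tr_{B_\dagger}u)(\lam)=\sum_\nu(B\otimes M(\lam):M(\lam+\nu))\;t(u)(\lam+\nu).
\end{equation}
Every Verma module is an integral combination of projectives in the Grothendieck group. So $t$ is determined by its value $t(\cdot)(\lam)$.

Take a finite projective resolution $B_\bullet\to R_\lam$. By (C) and \eqref{eq:projtr},
\begin{equation}\label{eq:lef}
\sum_i(-1)^i\,t(\tr_{(B_i)_\dagger}u)(\lam)=\sum_{w\in W_\lam}\eps(w)\,t(u)(w\lam).
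\end{equation}
The complex $(B_\bullet)_\dagger$ resolves $(R_\lam)_\dagger$ by projective right $\U_\lam$-modules. If $u\in(J_\lam)_\dagger$, left multiplication by $u$ on it is null-homotopic, and the left side of \eqref{eq:lef} vanishes. So if $t$ is anti-invariant under $W_\lam$, then $t(\cdot)(\lam)$ is a trace on $(R_\lam)_\dagger$. By (D) this proves the assertions about $\Hs_\lam$.

Now take $t=t_E$. The right side of \eqref{eq:lef} is $|W_\lam|\tr_Eu$. Since $(R_\lam)_\dagger=\bigoplus E'\otimes E'^*$, the left side is $\sum_{E'}\langle t_{E'},t_E\rangle\tr_{E'}u$.
\end{proof}

For the rest of this section $\lam$ is regular and dominant, and $\Var J_\lam=\overline{G\cdot f}$. Choose $\zeta\in Q$ which is orthogonal to $\Delta(\lam)$ and to no root outside the span of $\Delta(\lam)$. Let $\fl$ be its centralizer. For $y\in\Sl_\zeta$, the fiber $\varpi^{-1}(y)\subset\tilde\Sl_\zeta$ is a Springer fiber of $\fl$. Let $\Hs_{\lam,y}$ be the intersection of $\Hs_\lam$ with the image of $H_{2d}(\varpi^{-1}(y))$ in $\Hs$.

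\begin{Lem}\label{lem:decomp}
$\Hs_\lam$ is the direct sum of the $\Hs_{\lam,y}$, and the sum is orthogonal for $(\ ,\ )$. If $\g$ is simple, then $\dim\Hs_{\lam,y}\leq2$.
\end{Lem}
\begin{proof}
Taking nilpotent parts stratifies $\Sl_\zeta$ by the nilpotent orbits $\mathbb{O}$ of $\fl$. By transversality, the stratum of $\mathbb{O}$ has the same codimension as $\mathbb{O}$ has in the nilpotent cone of $\fl$. The decomposition theorem \cite{BM83} gives, as a module over the Weyl group of $\fl$,
\[
\Hs=\bigoplus_{(\mathbb{O},\mathcal{L})}V_{\mathbb{O},\mathcal{L}}\otimes H^0_c(\Sl_\zeta,IC(\mathbb{O},\mathcal{L})),
\]
where the $V_{\mathbb{O},\mathcal{L}}$ are the Springer representations of $\fl$. Let $\overline{\mathbb{O}}_\lam$ be the variety of the ideal $J_\lam$ formed for $\fl$. By Proposition \ref{pro:basis} for $\fl$, only orbits in $\overline{\mathbb{O}}_\lam$ contribute to $\Hs_\lam$. The codimension of $\mathbb{O}_\lam$ is $|\Delta(\lam)|=2d=\dim\Sl_\zeta$. So the strata in question form a finite set of points, all of type $\mathbb{O}_\lam$. This gives the decomposition. It is orthogonal because different fibers are disjoint.

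By Proposition \ref{pro:basis} and (D) for $\fl$, $\dim\Hs_{\lam,y}$ is at most the order of the component group of $\mathbb{O}_\lam$ in the adjoint group of $\fl$. These groups are trivial in type $A$, and $\fl$ has at most one simple factor of another type. So we may assume that $\fl=\g$ and that $\Delta(\lam)$ is a proper subsystem of full rank. Then $\Delta(\lam)^\vee$ is obtained by deleting a vertex from the extended Dynkin diagram of $\Delta^\vee$.

In types $B$, $C$, $D$, truncated induction gives Jordan types of the form $(2^{2b},1^*)$, $(2^b,1^*)$, $(3,2^{2b},1^*)$ respectively. Their component groups have order at most $2$. For the exceptional types, the middle column below lists the possible values of $\dim\mathbb{O}_\lam=|\Delta|-|\Delta(\lam)|$. The last column lists the dimensions of the orbits with $|A|>2$ \cite[\S8.4]{CM93}.
\[
\begin{array}{l|l|l}
G_2&6,8&10\\
F_4&16,28,34,36&40\\
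E_6&40,54&58\\
E_7&64,70,90,100&94,112\\
E_8&112,128,162,168,182,188,200,202&166,176,206,208,220,224,226
\end{array}
\]
In each row the two lists are disjoint.
\end{proof}

Put $\pi_\lam(\mu)=\prod_{\alpha\in\Delta_+(\lam)}\langle\mu,\alpha^\vee\rangle$, a polynomial of degree $d$. It divides every $t_E(u)$, by Lemma \ref{lem:tE}. In particular
\begin{equation}\label{eq:dim}
t_E(1)=\dim E\cdot\pi_\lam/\pi_\lam(\lam).
\end{equation}

\begin{Lem}\label{lem:point}
Each $c_E^0$ lies in a single $\Hs_{\lam,y}$.
\end{Lem}
\begin{proof}
For $y\in\Sl$ let $I_y\subset\C[\Sl]$ be its maximal ideal. Say that $c\in\Hs$ is \emph{concentrated at} $y$ if for all $\mu$ and $n$ there is an $r$ such that
\[
\Big(\int_ca\Big)(\zeta+\hbar\mu)=O(\hbar^n)\qquad\text{for all }a\in I_y^r.
\]
A cycle in $\varpi^{-1}(y)$ is concentrated at $y$, since a smooth trivialization moves it a distance $O(\hbar)$ in $\tilde\Sl$.

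Suppose that $\sum c_y=0$, where the $c_y$ are concentrated at distinct points. Given $a$ and $y$, replace $a$ by a function which agrees with it to high order at $y$ and vanishes to high order at the other points. We see that $\int_{c_y}a$ vanishes to every order at $\zeta$. So $c_y=0$. By Lemma \ref{lem:decomp}, it therefore suffices to show that $c_E^0$ is concentrated at some point.

Let $\mathcal{V}=\C[[\hbar^{1/2}]]$, with fraction field $\mathbb{K}$. Put $\mathcal{R}=\sum_j\mathcal{V}\,\hbar^jK_j\U$, so that $\mathcal{R}/\hbar^{1/2}\mathcal{R}=\C[\Sl]$. For regular dominant $\mu\in\lam+Q$, define a $\mathbb{K}$-linear trace on $\mathbb{K}\otimes\U$ by
\[
\theta_\mu(u)=t_E(u)(\mu+\zeta/\hbar).
\]
If $u\in K_j\U$, then $t_E(u)/\pi_\lam$ has degree at most $j$. Also $\pi_\lam$ is constant in the direction of $\zeta$. Hence $\theta_\mu(\mathcal{R})\subset\mathcal{V}$, and $\theta_\mu/\pi_\lam(\mu)$ modulo $\hbar^{1/2}$ does not depend on $\mu$.

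For $s=1/\hbar\in\Z$, $\theta_\mu$ specializes to the character of the simple module $E_{\mu+s\zeta}$. Its dimension $n_\mu$ does not depend on $s$. Let $\mathcal{E}$ be the quotient of $\mathbb{K}\otimes\U$ by the radical of the form $\theta_\mu(uu')$. Gram determinants are polynomials in $s$, so $\dim\mathcal{E}=n_\mu^2$. For almost all $s\in\Z$ the structure constants of $\mathcal{E}$ specialize to those of $\End E_{\mu+s\zeta}$. So $\mathcal{E}$ is central simple, with reduced trace $\theta_\mu$.

The image $\mathcal{R}_\mu$ of $\mathcal{R}$ spans $\mathcal{E}$ and has integral traces. So it is a finitely generated $\mathcal{V}$-module. It is commutative modulo $\hbar^{1/2}$. For an idempotent $\varepsilon\in\mathcal{R}_\mu$, Nakayama's lemma gives $\varepsilon\mathcal{R}_\mu(1-\varepsilon)=0$, so $\varepsilon$ is $0$ or $1$. Thus $\mathcal{R}_\mu$ is local, and its residue map is evaluation at a point $y\in\Sl$. Elements of its maximal ideal are topologically nilpotent. Hence $\theta_\mu\equiv n_\mu\operatorname{ev}_y$ modulo $\hbar^{1/2}$, and $y$ does not depend on $\mu$. Let $\mathcal{I}\subset\mathcal{R}$ be the preimage of $I_y$. For each $\mu$ and $n$ we obtain
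\begin{equation}\label{eq:small}
\theta_\mu(\mathcal{I}^r)\subset\hbar^n\mathcal{V}\qquad(r\gg0).
\end{equation}

Let $u\in\mathcal{R}$ have image $a\in\C[\Sl]$. By Theorem \ref{th:periods}, the coefficient of $\hbar^{n-d}$ in $\theta_\mu(u)$ is a polynomial in $\mu$ of degree at most $n$. Its part of degree $n$ is the coefficient of $\hbar^n$ in $(\int_{c_E^0}a)(\zeta+\hbar\mu)$. A polynomial of degree at most $n$ is determined by its values on a suitable finite set of regular dominant $\mu\in\lam+Q$. So \eqref{eq:small} shows that $c_E^0$ is concentrated at $y$.
\end{proof}

Let $\g$ be simple. Regard weights as classes in $H^2$ of the flag variety, with regular dominant weights ample, and put $\operatorname{vol}_\mu(c)=\int_c\mu^d$. Up to a nonzero constant, this is the period of the function $1$. We define
\begin{quote}
$\bB_\lam$ is the union over $y$ of the orthogonal bases of the $\Hs_{\lam,y}$ whose vectors satisfy $(c,c)=|W_\lam|$ and have one and the same positive volume $\operatorname{vol}_\lam(c)$.
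\end{quote}
In dimension at most $2$ there is at most one such basis. Existence is part of the next theorem. If $\Delta(\lam)$ is the root system of $\fl$, then $\mathbb{O}_\lam=0$, and $\bB_\lam$ consists of the classes of the flag varieties $\varpi^{-1}(y)$, for $y\in\Sl\cap G\cdot\zeta$.

\begin{Th}\label{th:cycles}
Let $\g$ be simple. There is a $W\times A$-equivariant isomorphism $\T\cong\Hs$ which carries $\{t_E\mid E\in\Irr_\lam\}$ bijectively onto $\bB_\lam$, for every regular dominant $\lam$ with $\Var J_\lam=\overline{G\cdot f}$.
\end{Th}
\begin{proof}
Identify $\T$ with $\Hs$ by Theorem \ref{th:periods}. Then $\langle c,c'\rangle=(\beta_0c,c')$, where $\beta_0$ is a scalar on each irreducible summand of $\Hs$. Choose a square root of each nonzero eigenvalue of $\beta_0$, and replace the eigenvalue $0$ by $1$. This gives an invertible operator $\beta$ which is a polynomial in $\beta_0$.

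By Proposition \ref{pro:basis} and Lemmas \ref{lem:decomp} and \ref{lem:point}, the decomposition $\Hs_\lam=\bigoplus\Hs_{\lam,y}$ is orthogonal for both forms, and both are nondegenerate on it. So $\beta_0$ and $\beta$ preserve each $\Hs_{\lam,y}$. The vectors $c_E=\beta c_E^0$ therefore give bases of the $\Hs_{\lam,y}$, and $(c_E,c_{E'})=|W_\lam|\delta_{E,E'}$.

The volume factors through the projection to $\Hs^A$, on which $\beta$ is a scalar. By \eqref{eq:dim}, $\operatorname{vol}_\lam(c_E)=\gamma\dim E$ for a constant $\gamma\neq0$ independent of $\lam$ and $E$. All $E\in\Irr_\lam$ have the same dimension, by (D). The sum $\sum_E\operatorname{vol}_\lam(c_E)^2/|W_\lam|$ is the squared norm of the real linear form $\operatorname{vol}_\lam$ on $\Hs_\lam$. So $\gamma$ is real. Replacing $\beta$ by $-\beta$ if necessary, we get $\gamma>0$.
\end{proof}

From now on we identify $\T$ with $\Hs$ by Theorem \ref{th:cycles}, and we write $c_E$ for $t_E$ when we think of it as a cycle.

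\section{Drinfeld--Sokolov reduction and trace functions}\label{sec:reduction}

Let $\g$ be simple, and let $\W^k$ be the universal $W$-algebra of $(\g,f)$ \cite{KW04}. It is the cohomology of a vertex superalgebra $C$ generated by the space
\[
\fa=\g\oplus\g_{1/2}\oplus\Pi\g_{>0}\oplus\Pi\g_{>0}^*.
\]
The generators are as follows.
\begin{itemize}
\item $J_x=x-\chi(x)$, of weight $1-j$ for $x\in\g_j$.
\item The neutral fields $\phi_x$, of weight $\frac12$. We put $\phi_x=0$ for $x\in\g_{\geq1}$.
\item The ghosts $\psi_x$ and $\psi^*_\alpha$, of weights $1-j$ and $j$ for $x\in\g_j$, $\alpha\in\g_j^*$.
\end{itemize}
The differential $\mathsf{d}$ is the zero mode of $\sum_i(J_{x_i}+\phi_{x_i})\psi_i^*-\frac12\sum c_{ij}^l\psi_i^*\psi_j^*\psi_l$. Its signs are those for $-f$, which is conjugate to $f$. In a Ramond twisted module, $a(z)=\sum_{n\in\Z}a_nz^{-n-\wt a}$. We have $\Zhu(\W^k)=\U$, and $K_j\U$ is the image of the vectors of weight at most $j$ \cite[\S8]{Ara15b}.

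Let $\fa'\subset\fa$ be spanned by $J_x,\phi_x,\psi_x$ with $x\in\m$, and by $\psi^*_\alpha$ with $\alpha|_\m=0$. Let $\mathbb{F}$ be the Fock module of $\phi,\psi,\psi^*$ whose vacuum is killed by the positive modes and by the zero modes from $\fa'$.

Let $\mathcal{C}$ be the category of $\Z_{\geq0}$-graded $\widehat\g$-modules of level $k$ whose graded pieces are Whittaker. For $M\in\mathcal{C}$, the space $C(M)=M\otimes\mathbb{F}$ is a Ramond twisted $C$-module, with $x_n=xt^n+\frac k2(h|x)\delta_{n,0}$. So its cohomology $H_f^\bullet(M)$ is a graded Ramond twisted $\W^k$-module. Each graded piece $C(M)_n$ is a bounded complex. By Shapiro's lemma and (A), the cohomology of $C(M)_0$ is the $\U$-module $\Wh(M_0)$, in cohomological degree $0$.

For a $\g$-module $N$, let $\Ind N$ and $\Coind N$ be the graded $\widehat\g$-modules of level $k$ induced and coinduced from the top $N$. Let $\widehat L(N)$ be the image of $\Ind N\to\Coind N$.

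By \cite[Theorem 4.1]{KW04}, $\W^k$ is strongly generated by cocycles $W^x$, where $x$ runs over a homogeneous basis of $\g^f$. The difference $W^x-J_x$ is a sum of monomials in the generators, each of which has a derivative or at least two factors. Let $\mathsf{M}_n^-$ and $\mathsf{M}_n^+$ be the sets of ordered monomials of degree $n$ in the negative and in the positive modes of the $W^x$.

\begin{Lem}\label{lem:pbw}
For a Whittaker module $N$, the following maps are quasi-isomorphisms:
\begin{align*}
\bigoplus_{w\in\mathsf{M}^-_n}C(\Ind N)_0&\to C(\Ind N)_n,&(v_w)&\mapsto\sum wv_w,\\
C(\Coind N)_n&\to\bigoplus_{w\in\mathsf{M}^+_n}C(\Coind N)_0,&v&\mapsto(wv).
\end{align*}
\end{Lem}
\begin{proof}
For $N=Y$ these are maps of bounded complexes of free right $\U$-modules. The general case follows from this one by applying $\otimes_\U\Wh(N)$. So let $N=Y$.

Give a generator $a$, its derivatives and its modes the \emph{order} $\wt a-\frac14$. This filters $C$ and the algebra $\mathbb{U}$ generated by the modes of the generators. The supercommutator of modes of $a$ and $b$ is a mode of a generator of weight $\wt a+\wt b-1$, plus a scalar which occurs only if $\wt a+\wt b\geq1$. So $\gr\mathbb{U}=S(\fa[t^{\pm1}])$. On a filtered $\mathbb{U}$-module, the modes of a vector of $C$ of order $r$ raise the filtration by at most $r$. This follows from the Borcherds identity, by induction on the number of factors.

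Modulo terms of lower order, $W^x=J_x$, and $\mathsf{d}$ acts on $\fa$ by the linear differential
\[
\psi_x\mapsto J_x+\phi_x,\qquad J_x\mapsto\sum_i\chi([x_i,x])\psi_i^*,\qquad\phi_x\mapsto-\sum_i\chi([x_i,x])\psi_i^*.
\]
The cohomology of $\fa$ is $\g^f$, in cohomological degree $0$.

The module $C(\Ind Y)$ is generated by a cocycle $v_0$, subject to being killed by the positive modes and by the zero modes from $\fa'$. Filter it by $\Gamma_r=\mathbb{U}_{\leq r}v_0$. The differential preserves this filtration. The associated graded complex is $S(\fa[t^{-1}]t^{-1})\otimes S(\fa/\fa')$, with the linear differential. All elements of $\fa/\fa'$ have positive order. So in each degree $n$ the filtration is bounded below and exhaustive. The associated graded of the first map is induced by $\g^f\hookrightarrow\fa$, and is a quasi-isomorphism. Hence so is the map itself.

Next, $C(\Coind Y)_n=\Hom(\mathbb{U}_n^+,C(\Ind Y)_0)$, where $\mathbb{U}_n^+$ is spanned by the monomials of degree $n$ in positive modes. Let $\Gamma_r$ consist of the vectors $v$ such that $uv\in\Gamma_{r+s}C(\Ind Y)_0$ for all $u\in\mathbb{U}^+_n$ of order at most $s$, and all $s$. By the PBW theorem this makes $C(\Coind Y)$ a filtered $\mathbb{U}$-module. It is again bounded below and exhaustive in each degree. The identity $u\mathsf{d}v=\pm(\mathsf{d}uv-[\mathsf{d},u]v)$ shows that $\mathsf{d}$ preserves it. It also shows that the associated graded complex is
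\[
\Hom\big(S(\fa[t]t)_n,\,S(\fa/\fa')\big)
\]
with the linear differential. The associated graded of the second map is restriction to $S(\g^f[t]t)_n$, which is a quasi-isomorphism.
\end{proof}

For a simple $\U$-module $E$, let $\mathbf{L}(E)$ be the simple Ramond twisted $\W^k$-module with top $E$.

\begin{Pro}\label{pro:exact}
We have $H_f^i=0$ on $\mathcal{C}$ for $i\neq0$. If $N$ is a simple Whittaker module, then $H_f^0(\widehat L(N))=\mathbf{L}(\Wh N)$.
\end{Pro}
\begin{proof}
We prove $H^i_f(M)_n=0$ by induction on $n$. The kernel and cokernel of $\Ind M_0\to M$ start in degree at least $1$, so the induction hypothesis applies to them. Lemma \ref{lem:pbw} and the long exact sequences then give the vanishing for $i>0$. The map $M\to\Coind M_0$ gives it in the same way for $i<0$.

So $H_f^0$ is exact, and $H_f^0(\widehat L(N))$ is the image of $H_f^0(\Ind N)\to H^0_f(\Coind N)$. By Lemma \ref{lem:pbw}, the source is generated by its top, and every nonzero graded submodule of the target meets its top. So the image is simple.
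\end{proof}

Now let $k$ be admissible and let $f$ lie in the open orbit of the associated variety of $L_k(\g)$. For $\lam\in\h^*$ let $\widehat W(\lam)$ be the integral Weyl group of $\lam+\kappa\Lambda_0$. It acts on $\h^*$ by affine maps. We put
\[
Pr^k=\{\lam\in P+\kappa P^\vee\mid\langle\lam+\kappa\Lambda_0,\alpha^\vee\rangle\notin\Z_{\leq0}\text{ for all positive real roots }\alpha\}.
\]
The simple highest weight $L_k(\g)$-modules are the $\widehat L(L(\lam))$ with $\lam\in Pr^k$ \cite{Ara16}. In particular $\Var J_\lam\subset\overline{G\cdot f}$ for $\lam\in Pr^k$. By (D), equality holds if and only if $|\Delta(\lam)|=2d$. Put
\[
I=\bigsqcup_{\lam\in[Pr^k_\circ]}\Irr_\lam.
\]
For $E\in\Irr_\lam$ and $\pp\in\mathcal{P}$ define
\begin{equation}\label{eq:theta}
\vartheta_E(\pp,\tau)=\frac{1}{|W_\lam|\,\eta(\tau)^{\ell+2d}}\sum_{w\in\widehat W(\lam)}\eps(w)\,\pp(c_E)(w\lam)\,\qq^{|w\lam|^2/2\kappa}.
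\end{equation}
Let $\vartheta(\pp)$ and $\Tr(a)$ be the vectors with components $\vartheta_E(\pp,\tau)$ and $\Tr_{\mathbf{L}(E)}(a,\tau)$, for $E\in I$.

\begin{Th}\label{th:trace}
Let $a\in\W^k$ be a sum of vectors of weight at most $j$, with image $[a]\in\U$. Then, as formal series,
\[
\Tr(a)\in\vartheta(\pp_{[a]})+\sum_{\pp\in\mathcal{P}_{j-1/2}}\C[[\qq]]\,\vartheta(\pp).
\]
In particular $\Tr(\mathbf{1})=\vartheta(\pp_1)$.
\end{Th}
\begin{proof}
By Lemma \ref{lem:pbw}, $H_f^0(\Ind Y)_n$ is a free right $\U$-module with basis $\mathsf{M}_n^-$. For Whittaker $N$ we have $H^0_f(\Ind N)=H_f^0(\Ind Y)\otimes_\U\Wh(N)$. Let $u_n(a)\in\U$ be the matrix trace of $o(a)$ in this basis. The commutator of modes of vectors of weights $j$ and $j'$ is a sum of modes of vectors of weight at most $j+j'-1$. Moving $o(a)$ through a basis monomial and reordering therefore gives
\begin{equation}\label{eq:un}
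u_n(a)\in|\mathsf{M}^-_n|\,[a]+K_{j-1/2}\U,\qquad\sum_n|\mathsf{M}_n^-|\,\qq^n=\prod_{n\geq1}(1-\qq^n)^{-\ell-2d}.
\end{equation}

Let $N$ be any $R_\lam$-module. The map $(\Ind N)_n\to(\Coind N)_n$ is obtained by tensoring $N$ with a map between bimodules of the form $F\otimes R_\lam$. These are semisimple. So $\widehat L(N)_n=\widehat L(R_\lam)_n\otimes N$, where $\widehat L(R_\lam)_n$ is a direct sum of bimodules $R_\mu$.

Arguing degree by degree, we can write $[\widehat L(N)]$ as a sum $\sum_{n,\mu}m_{n,\mu}\qq^n[\Ind(R_\mu\otimes N)]$ in the completed Grothendieck group, with integers $m_{n,\mu}$ independent of $N$. To find them, take $N=L(\lam)$ and use the Kac--Wakimoto character formula \cite{KW88}. This gives
\[
[\widehat L(N)]=\frac1{|W_\lam|}\sum_{w\in\widehat W(\lam)}\eps(w)\,\qq^{(|w\lam|^2-|\lam|^2)/2\kappa}\,[\Ind(R_{w\lam}\otimes N)].
\]
Now take $N=Y\otimes_\U E$. By Proposition \ref{pro:exact} and Lemma \ref{lem:tE},
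\[
\sum_n\qq^n\tr_{\mathbf{L}(E)_n}o(a)=\frac{1}{|W_\lam|}\sum_{n,w}\eps(w)\,t_E(u_n(a))(w\lam)\,\qq^{n+(|w\lam|^2-|\lam|^2)/2\kappa}.
\]

It remains to find $L_0-\mathbf{c}/24$ on $E$. The affine factor of $C$ contributes $|\lam|^2/2\kappa-\dim\g/24$, by the strange formula. Shifting the conformal vector by $\frac12\partial h$ changes $L_0$ and $\mathbf{c}/24$ by the same constant. Each pair of ghosts contributes $\frac1{12}$, and each neutral field $-\frac1{24}$. Since $\dim\g-2\dim\g_{>0}+\dim\g_{1/2}=\ell+2d$, the total is
\begin{equation}\label{eq:T}
|\lam|^2/2\kappa-(\ell+2d)/24.
\end{equation}
Together with \eqref{eq:un}, this proves the theorem.
\end{proof}

\section{Theta series with coefficients in the Springer representation}\label{sec:theta}

Let $r^\vee$ be the lacing number, and put $\Lambda=Q\cap\kappa Q^\vee$. If $(q,r^\vee)=1$, then $\Lambda=pQ^\vee$. If $r^\vee\mid q$, then $\Lambda=pQ$. In both cases $\Lambda$ is even for the form $(\ |\ )/\kappa$. Its dual lattice is $\Lambda^*=P+\kappa P^\vee$, which is $\frac1qP$ in the first case and $\frac1qP^\vee$ in the second.

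The group $D=\Lambda^*/\Lambda$ has order $N_\kappa$. Besides the linear action, $W$ acts on $D$ by
\[
w*(\nu-\kappa\xi)=w\nu-\kappa\xi\qquad(\nu\in P,\ \xi\in P^\vee).
\]
This is well defined, since $w\nu-\nu\in\Lambda$ for $\nu\in P\cap\kappa P^\vee$. Both actions preserve the discriminant form, and the linear action normalizes the other. For $\lam=\nu-\kappa\xi$, the group $\widehat W(\lam)$ consists of the maps $x\mapsto w(x+\kappa\xi)-\kappa\xi+\gamma$, with $w\in W$ and $\gamma\in\Lambda$. So $\widehat W(\lam)\lam$ is the preimage of the $*$-orbit of $\lam$. Put
\[
\mathcal{F}=\{\Phi:D\to\Hs\mid\Phi(w*x)=\eps(w)\Phi(x),\ \Phi(wx)=w\Phi(x)\text{ for }w\in W\}.
\]
For $E\in\Irr_\lam$ let $\Phi_E=|W_\lam|^{-1}\sum_{y,w\in W}\eps(w)\,yc_E\,\delta_{y(w*\lam)}$.

\begin{Lem}\label{lem:F}
The $\Phi_E$, $E\in I$, form an orthogonal basis of $\mathcal{F}$, of vectors of equal length. Moreover $\Phi_E(\lam)=c_E$.
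\end{Lem}
\begin{proof}
If $x$ is fixed by a reflection in $\widehat W(x)$, then every $\Phi\in\mathcal{F}$ vanishes at $x$. The other $*$-orbits are free, and each of them is represented by a unique $\lam\in Pr^k$.

Suppose that $y(w*\lam)=\lam$ in $D$. Then $y\lam-\lam\in Q$, so $y\in W_\lam$. For $y\in W_\lam$ we have $y\lam=y*\lam$ in $D$. Hence $w=y^{-1}$. So the only condition on the value $\Phi(\lam)$ is that it lies in $\Hs_\lam$.

For $y\in W$, the coset $yW_\lam$ contains an element $y'$ with $y'\Delta_+(\lam)\subset\Delta_+$, and then $y'\lam\in Pr^k$. So two elements of $Pr^k$ are related by the two actions if and only if they are $W$-conjugate. By Proposition \ref{pro:basis} we get $\mathcal{F}\cong\bigoplus_{\lam\in[Pr^k_\circ]}\Hs_\lam$.

The function $\Phi_E$ is supported on $|W|^2/|W_\lam|$ points. By Theorem \ref{th:cycles} the $\Phi_E$ are orthogonal, of squared length $|W|^2$.
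\end{proof}

The Fourier transform
\[
\widehat\Phi(x)=N_\kappa^{-1/2}\sum_{x'\in D}e^{-2\pi i(x|x')/\kappa}\Phi(x')
\]
is unitary and preserves $\mathcal{F}$. Define a matrix $\bS'$ by $i^d\,\widehat\Phi_E=\sum_{E'}\bS'_{E,E'}\Phi_{E'}$.

\begin{Pro}\label{pro:S'}
The matrix $\bS'$ is unitary, and its entries are given by the formula in Main Theorem, with $c=c_E$ and $c'=c_{E'}$. If $\pp\in\mathcal{P}$ is homogeneous of degree $j+d$, then
\[
\vartheta(\pp,-1/\tau)=\tau^j\,\bS'\,\vartheta\big(e^{\kappa\nabla^2/4\pi i\tau}\pp,\ \tau\big).
\]
\end{Pro}
\begin{proof}
Unitarity follows from Lemma \ref{lem:F}. We have $\bS'_{E,E'}=i^d(\widehat\Phi_E(\lam'),c_{E'})/|W_{\lam'}|$. Replacing $w$ by $y^{-1}w$ in the definition of $\Phi_E$ gives
\begin{equation}\label{eq:hat}
\widehat\Phi_E(x)=\frac{1}{|W_\lam|\sqrt{N_\kappa}}\sum_{y,w\in W}\eps(yw)\,e^{-2\pi i(w\nu-\kappa y\xi|x)/\kappa}\,yc_E.
\end{equation}
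Put $x=\nu'-\kappa\xi'$. Since $(w\nu|\xi')\equiv(\nu|\xi')$ and $(y\xi|\nu')\equiv(\xi|\nu')$ modulo $\Z$, we obtain the formula.

We have $\pp(yc)(y\mu)=\pp(c)(\mu)$. So \eqref{eq:theta} can be written as
\begin{equation}\label{eq:theta2}
\vartheta_E(\pp,\tau)=\frac1{|W|\,\eta(\tau)^{\ell+2d}}\sum_{\mu\in\Lambda^*}\pp(\Phi_E(\mu))(\mu)\,\qq^{|\mu|^2/2\kappa}.
\end{equation}
Apply Poisson summation, that is, differentiate \cite[Theorem 13.5]{Kac90} at $z=0$. Under $\tau\mapsto-1/\tau$ the sum is multiplied by $(-i\tau)^{\ell/2}\tau^{j+d}$, while $\Phi_E$ is replaced by $\widehat\Phi_E$ and $\pp$ by $e^{\kappa\nabla^2/4\pi i\tau}\pp$. The eta factor contributes $(-i\tau)^{-\ell/2-d}$.
\end{proof}

Put $\rho_0=\rho$ if $(q,r^\vee)=1$, and $\rho_0=\rho^\vee$ otherwise. The shortest $W$-regular vectors in $\Lambda^*$ are the conjugates of $\mu_0=\rho_0/q$.

\begin{Lem}\label{lem:growth}
For every $E\in I$, the series $\vartheta_E(\pp_1,-1/\tau)$ begins with a nonzero multiple of $\qq^{|\mu_0|^2/2\kappa-(\ell+2d)/24}$.
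\end{Lem}
\begin{proof}
By Corollary \ref{co:P}, $\pp_1$ is homogeneous of degree $d$ and harmonic. So the series is $i^d$ times \eqref{eq:theta2} with $\widehat\Phi_E$ in place of $\Phi_E$. Functions in $\mathcal{F}$ vanish at $W$-singular points. By \eqref{eq:dim} and \eqref{eq:hat}, the coefficient of the stated power is a nonzero multiple of
\[
\sum_w\eps(w)e^{-2\pi i(\nu|w\rho_0)/p}\cdot\sum_y\eps(y)\,\pi_\lam(y\rho_0)\,e^{2\pi i(\xi|y\rho_0)/q}.
\]
The first sum is a Weyl denominator, of $\Delta$ or of $\Delta^\vee$, evaluated at $-\nu/p$. It is nonzero because $\lam$ is regular for $\widehat W(\lam)$. The second is, up to a constant, $\pi_\lam(\partial)$ applied to the same denominator at $\xi/q$. The factors of the denominator that vanish at $\xi/q$ are exactly those of $\Delta_+(\lam)$. So near $\xi/q$ it is a unit times a translate of $\pi_\lam$. Since $\pi_\lam(\partial)\pi_\lam\neq0$, the second sum is nonzero.
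\end{proof}

\section{Proof of Main Theorem}\label{sec:proof}

Write $\W=\W_k(\g,f)$. It is the simple quotient of the reduction $H_f^0(L_k(\g))$. Arakawa's theorem \cite[Theorem 8.1]{Ara15b} gives
\[
\Zhu(H_f^0(L_k(\g)))=\Zhu(L_k(\g))_\dagger.
\]
By \cite{AvE23}, $\Zhu(L_k(\g))$ is the product of the algebras $U/J_\lam$, with $\lam$ running over $Pr^k$ up to $W$-conjugacy. By (D), $\Zhu(\W)$ is therefore semisimple, and the simple Ramond twisted $\W$-modules are the $\mathbf{L}(E)$ with $E$ in a subset $I_0\subset I$. This subset is nonempty \cite{McR}. It is stable under $A$, since automorphisms of $\W^k$ preserve the maximal ideal. Equation \eqref{eq:defS} holds with a matrix $\bS$ indexed by $I_0$ \cite{Zhu96,vE13}.

\begin{Lem}\label{lem:unitary}
The matrix $\bS$ is unitary.
\end{Lem}
\begin{proof}
The $S$-matrix of a strongly rational vertex operator algebra is unitary \cite{Hua08,DLN15}. If $\W$ is $\Z$-graded, it is strongly rational \cite[Main Theorem 4]{McR}, and we are done.

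Otherwise let $\W^0$ be its part of integral weight, the fixed-point algebra of the involution $e^{2\pi iL_0}$. The proof of the same theorem in \cite{McR} establishes that $\W^0$ is strongly rational. The involution is induced by $\exp(\pi ih)\in G$. This element lies in the center of the Bala--Carter Levi subgroup of $f$, because distinguished elements are even. That center is connected, so the involution fixes every $\mathbf{L}(E)$. Hence each $\mathbf{L}(E)$ is the sum of two simple $\W^0$-modules, and all these summands are pairwise non-isomorphic \cite{MT04}. So $\bS$ is the restriction of the $S$-matrix of $\W^0$ to an invariant subspace, written in an orthogonal basis of vectors of equal length.
\end{proof}

\begin{Pro}\label{pro:all}
$I_0=I$.
\end{Pro}
\begin{proof}
Put $\ch_E=\Tr_{\mathbf{L}(E)}(\mathbf{1})=\vartheta_E(\pp_1)$. The function $\sum_{E\in I}|\ch_E|^2$ is invariant under $\tau\mapsto-1/\tau$, by Proposition \ref{pro:S'}. So is $\sum_{E\in I_0}|\ch_E|^2$, by Lemma \ref{lem:unitary}. Hence so is the sum over $I\setminus I_0$.

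Let $I_1$ be $I_0$ or $I\setminus I_0$, and suppose that it is nonempty. Let $\tau\to i\infty$, and compare Lemma \ref{lem:growth} with \eqref{eq:T}. We find that $I_1$ meets some $\Irr_\lam$ with $|\lam|=|\mu_0|$, that is, with $\lam\in W\mu_0$. There is only one such $\lam$ in $[Pr^k_\circ]$. But $A$ acts transitively on $\Irr_\lam$ and preserves $I_0$. So $I_0$ and $I\setminus I_0$ cannot both be nonempty.
\end{proof}

\begin{Th}\label{th:S=S'}
$\bS=\bS'$.
\end{Th}
\begin{proof}
Let $\mathcal{K}$ be the field of meromorphic functions on the upper half plane. For $j\in\Z$, let $\mathcal{L}_j\subset\mathcal{K}^I$ be the $\mathcal{K}$-span of the $\vartheta(\pp)$ with $\pp\in\mathcal{P}_j$. Degrees of polynomials are integers, so Corollary \ref{co:P} gives $\mathcal{P}_{j-1/2}=\mathcal{P}_{j-1}$. Also $\mathcal{L}_{-1}=0$.

The series $\Tr(a)$ converge, since $\W$ is $C_2$-cofinite. By Cramer's rule, the formal relations of Theorem \ref{th:trace} give relations over $\mathcal{K}$. Thus, for $a$ of weight $j$ in Zhu's grading,
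\begin{equation}\label{eq:lead}
\Tr(a)\equiv\vartheta(\pp_{[a]})\pmod{\mathcal{L}_{j-1}}.
\end{equation}
These vectors span $\mathcal{L}_j/\mathcal{L}_{j-1}$. By induction, $\mathcal{L}_j$ is spanned by the $\Tr(a)$ with $a$ of integral weight at most $j$. The leading coefficient of $\vartheta_E(\pp_u)$ is $\tr_Eu$, and the characters of the $E\in I$ are linearly independent. So $\mathcal{L}_j=\mathcal{K}^I$ for large $j$.

Let $\sigma$ be the semilinear map $v(\tau)\mapsto v(-1/\tau)$ of $\mathcal{K}^I$. By \eqref{eq:defS}, $\bS^{-1}\sigma$ preserves each $\mathcal{L}_j$, and it multiplies the class \eqref{eq:lead} by $\tau^j$. By Corollary \ref{co:P} and Proposition \ref{pro:S'}, $\bS'^{-1}\sigma$ preserves each $\mathcal{L}_j$ and multiplies the same class by $\tau^j$. Therefore the linear map
\[
(\bS'^{-1}\sigma)(\bS^{-1}\sigma)^{-1}=\bS'^{-1}\bS
\]
preserves the flag $\mathcal{L}_\bullet$ and is the identity on its successive quotients. So the constant matrix $\bS'^{-1}\bS$ is unipotent. It is also unitary, by Proposition \ref{pro:S'} and Lemma \ref{lem:unitary}. Hence it is the identity.
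\end{proof}

Part (i) of Main Theorem follows from Proposition \ref{pro:all}, Theorem \ref{th:cycles} and \eqref{eq:T}. Part (ii) follows from Theorem \ref{th:S=S'} and Proposition \ref{pro:S'}. \qed

\begin{Ex}
Let $f$ be subregular. Then $\Hs$ is the complexified root lattice of the Kleinian singularity $\Sl_0$, and $\Delta_+(\lam)$ is a single root. The set $\bB_\lam$ consists of the roots of that lattice which lie over it. In simply laced types there is one such root, as in \cite{AvE23}.

Take $\g$ of type $G_2$ and $\kappa=4/5$, so that $\mathbf{c}=-66/5$. The lattice is $D_4$ and $A=S_3$. The set $[Pr^k_\circ]$ has four elements. Two of them have a long integral root and $|\bB_\lam|=3$. The other two have a short one and $|\bB_\lam|=1$. So there are eight simple modules.

Let $\lam=\rho-\frac45\xi$, where $\xi$ is the fundamental coweight orthogonal to the long simple root. Its three modules have conformal weight $-2/5$ and the same character. For $c\neq c'$ in $\bB_\lam$, Main Theorem gives
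\[
\bS_{(\lam,c),(\lam,c)}-\bS_{(\lam,c),(\lam,c')}=-\frac{2}{\sqrt5}\sin\frac{2\pi}{5}.
\]
This number comes entirely from the nontrivial local system on the subregular orbit. It agrees with the corresponding number for the third tensor power of the $(2,5)$ Virasoro model, which also has central charge $-66/5$ and eight simple modules.
\end{Ex}

\end{document}
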